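\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\III}{\mathrm{III}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Vect}{\mathsf{Vec}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Representations of amenable tensor categories\\ on type III factors}
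\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the fully faithful representations of an amenable unitary tensor category $\cC$ on the hyperfinite factor of type $\III_\lambda$, for every $0<\lambda\le1$. No central freeness is assumed. The complete invariant is a braided functor from a countable subgroup of $\bbR$ to the Drinfeld center of $\cC$. It records which modular automorphisms occur in the representation, and how they commute with the other objects. We also determine its range.

As a consequence, we classify all amenable subfactors of these factors, including the type $\III_1$ subfactors whose type II and type III principal graphs differ. We also show that Morita equivalent amenable categories have equivalent commutants whenever their invariants agree.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cC$ be a unitary tensor category and $M$ a factor. In this article, a \emph{representation} of $\cC$ on $M$ is a fully faithful unitary tensor functor
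\[
\alpha:\cC\to\Bim(M).
\]
Its \emph{commutant} $\cC'$ is the category of $M$-$M$-bimodules equipped with a unitary half-braiding with the image of $\alpha$.

Henriques and Penneys \cite{HP} proved that Morita equivalent unitary fusion categories have equivalent commutants, provided the factors are hyperfinite and either both of type II or both of type $\III_1$. Their proof rests on the fact, due to Popa, Izumi and Tomatsu \cite{Pop95,Izu17,Tom}, that a unitary fusion category has only one representation on such a factor. For infinite amenable categories in type $\III_1$, this fails. For example, $\bbZ$ acts by the modular automorphisms $n\mapsto\sigma_{nt}$, and different $t\ne0$ give different representations. Tomatsu's theorem \cite{Tom} covers the \emph{centrally free} representations, which are those containing no outer modular automorphism. Our goal is to classify all of them.

A \emph{modular datum} on $\cC$ is a countable subgroup $\Lambda\subset\bbR$ together with a unitary braided tensor functor
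\[
\nu:\Vect_\Lambda\to Z(\cC),
\]
where $\Vect_\Lambda$ has trivial associator and braiding. Its \emph{kernel} $\Lambda_0$ is the set of $t$ such that the object of $\cC$ underlying $\nu(t)$ is trivial. Modular automorphisms carry canonical half-braidings. So the ones that occur in a representation form a modular datum, the \emph{modular invariant} (Def.~\ref{def:inv}). Its kernel is Connes' group $T(M)$. In type $\III_\lambda$, this group is $\frac{2\pi}{\log\lambda}\bbZ$ if $0<\lambda<1$, and $0$ if $\lambda=1$.

\begin{thmalpha}[Thm.~\ref{thm:main}]\label{A}
Let $\cC$ be an amenable unitary tensor category, and let $M$ be the hyperfinite factor of type $\III_\lambda$, $0<\lambda\le1$. Then the modular invariant is a bijection
\[
\left\{\parbox{4cm}{\centering\rm Representations of $\cC$ on $M$, up to isomorphism}\right\}
\;\cong\;
\left\{\parbox{5.4cm}{\centering\rm Modular data on $\cC$ with kernel $T(M)$, up to isomorphism}\right\}.
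\]
\end{thmalpha}

If $\cC$ is fusion and $\lambda=1$, then $\Lambda$ is finite, hence zero, and we recover the uniqueness theorem above. For $\cC=\Vect_G$, the theorem belongs to the classification of actions of amenable groups on injective factors \cite{Con75,Ocn,ST,KST92,KST98}. In that setting one can take tensor products of actions, an operation which is not available for a general $\cC$.

Popa classified the strongly amenable hyperfinite subfactors of type $\III_1$ whose type II and type III principal graphs agree \cite{Pop95} (see also \cite{Mas,Tom}, and \cite{Loi,Pop95} for type $\III_\lambda$). By Izumi \cite{Izu93}, the two graphs differ exactly when an outer modular automorphism occurs in the standard invariant. To our knowledge, that case had remained open in general.

\begin{thmalpha}[Thm.~\ref{thm:sub}]\label{B}
A finite index inclusion of hyperfinite factors of types $\III_\lambda$ and $\III_\mu$, $\lambda,\mu>0$, with amenable standard invariant is determined up to isomorphism by its standard invariant together with its modular invariant.
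\end{thmalpha}

The modular invariant lives in the Drinfeld center, so it can be compared across a Morita equivalence. This gives the amenable version of the type $\III_1$ case of \cite[Thm.~B]{HP}:

\begin{thmalpha}[Thm.~\ref{thm:comm}]\label{C}
Let $\cC_0$ and $\cC_1$ be Morita equivalent amenable unitary tensor categories, represented on hyperfinite factors of types $\III_{\lambda_0}$ and $\III_{\lambda_1}$, $\lambda_i>0$. If the induced equivalence $Z(\cC_0)\simeq Z(\cC_1)$ matches the modular invariants, then $\cC_0'\simeq\cC_1'$ as $\rm W^*$-tensor categories.
\end{thmalpha}

The uniqueness part of Theorem~\ref{A} is proved in two steps. Let $\alpha$ and $\beta$ have the same invariant $(\Lambda,\nu)$, and let $Q$ be a second copy of $M$. The representations $\alpha\otimes\id_Q$ and $\beta\otimes\id_Q$ are centrally free, hence isomorphic by Tomatsu's theorem. We observe that \emph{every} isomorphism between them is compatible with the modular action of $\Lambda$ on $Q$. Therefore
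\[
\alpha\otimes\id_P\cong\beta\otimes\id_P,\qquad\text{where } P=Q\rtimes(\Lambda/\Lambda_0).
\]
We then prove that $\alpha\cong\alpha\otimes\id_P$. The idea of reducing a classification to the absorption of an infinite tensor product comes from Connes' work on injective factors \cite{Con76,Con85}. Our averaging over F{\o}lner sets is in the spirit of the Rokhlin towers of \cite{Ocn,Tom} and of Popa's local quantization \cite{Pop94}. Here the averaging takes place modulo $\Lambda$, and leaves an error which we compute exactly.

We do not treat factors of type $\III_0$.

\section{Representations and their modular invariants}

\subsection{Amenable tensor categories}

A \emph{unitary tensor category} is a rigid $\rm C^*$-tensor category with simple unit and a countable set $\Irr(\cC)$ of isomorphism classes of simple objects. For $b,c,e\in\Irr(\cC)$, put
\[
p_b(c,e):=\frac{d(e)\dim\cC(e,c\otimes b)}{d(c)d(b)},\qquad\text{so that}\quad\sum_ep_b(c,e)=1.
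\]
Amenability is meant in the sense of \cite{HI}. It implies that for every finite $S\subset\Irr(\cC)$ and every $\epsilon>0$, there is a non-empty finite $F_0\subset\Irr(\cC)$ with
\begin{equation}\label{eq:Folner}
\sum_{b\in S}\sum_{c\in F_0}\sum_{e\notin F_0}d(c)^2p_b(c,e)\le\epsilon\sum_{c\in F_0}d(c)^2 .
\end{equation}

\subsection{Representations and crossed products}

All factors have separable predual. For $M$ an infinite factor, we replace dualizable bimodules by the category $\End(M)$ of finite index endomorphisms, with composition as tensor product. We write $(\rho,\rho')$ for the space of intertwiners from $\rho$ to $\rho'$. An \emph{isomorphism} of representations consists of an isomorphism of factors $\theta$ and a unitary monoidal natural isomorphism $\theta\alpha_c\theta^{-1}\to\beta_c$.

The standard left inverse of $\rho$ is $L_\rho(x)=R^*\bar\rho(x)R$, where $R\in(\id,\bar\rho\rho)$ is the isometry given by a standard solution of the conjugate equations. It satisfies
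\begin{equation}\label{eq:left}
L_\rho(\rho(a)x\rho(b))=aL_\rho(x)b,\qquad L_{\rho\rho'}=L_{\rho'}L_\rho,\qquad x\le d(\rho)^2\rho L_\rho(x)\ \ (x\ge0).
\end{equation}
If $\rho=\sum V_k\rho_k(\cdot)V_k^*$ is a direct sum, then $L_\rho=\sum\frac{d(\rho_k)}{d(\rho)}L_{\rho_k}(V_k^*\cdot V_k)$.

Given a representation $\alpha$, let $\cG(\alpha)$ be the following model for the invertible objects of its commutant. An object is an automorphism $\gamma$ with a unitary half-braiding $e(c)\in(\gamma\alpha_c,\alpha_c\gamma)$. A morphism $(\gamma,e)\to(\gamma',e')$ is a unitary $u\in(\gamma,\gamma')$ with $e'(c)u=\alpha_c(u)e(c)$. The tensor product is $(\gamma\gamma',e\,\gamma(e'))$ on objects and $u\otimes u'=u\gamma(u')$ on morphisms. An isomorphism of representations induces an isomorphism of these categories.

A \emph{commuting action} of a countable group $G$ is a strict homomorphism $t\mapsto(\gamma_t,e_t)\in\cG(\alpha)$. Let $\ell_t\in M\rtimes_\gamma G$ be the canonical unitaries. The formulas
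\[
\hat\alpha_c|_M=\alpha_c,\qquad\hat\alpha_c(\ell_t)=e_t(c)\ell_t
\]
define endomorphisms of the crossed product. As $e_t$ is a half-braiding, they form a tensor functor $\hat\alpha$, with the same effect on morphisms and the same tensorators as $\alpha$. A monoidal isomorphism $z_t:(\gamma_t,e_t)\to(\gamma'_t,e'_t)$ between commuting actions gives an isomorphism $\ell'_t\mapsto z_t\ell_t$ of crossed products, which intertwines the two functors.

\subsection{The modular invariant}

Let $\varphi$ be a faithful normal semifinite weight on $M$. The core of $M$ is generated by $M$ and by unitaries $\varphi^{it}$ implementing $\sigma^\varphi_t$. For $\rho\in\End(M)$, put
\[
\eps^\varphi_t(\rho):=d(\rho)^{it}\,[D\varphi\circ L_\rho:D\varphi]_t\ \in\ (\sigma_t^\varphi\rho,\rho\sigma_t^\varphi).
\]
Izumi \cite[\S2]{Izu03} showed that $\varphi^{it}\mapsto\eps_t^\varphi(\rho)\varphi^{it}$ extends $\rho$ to the core. This extension is independent of $\varphi$, and is compatible with composition and with intertwiners. It follows that:
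\begin{enumerate}
\item[(M1)] $\eps^\varphi_t$ is a half-braiding with all of $\End(M)$, and $t\mapsto\Sigma^\varphi_t:=(\sigma^\varphi_t,\eps^\varphi_t)$ is a strict homomorphism.
\item[(M2)] The cocycle $v_t=[D\varphi':D\varphi]_t$ is a monoidal isomorphism $\Sigma^\varphi\to\Sigma^{\varphi'}$. In particular, $\eps^{\varphi'}_t(\rho)v_t=\rho(v_t)\eps^\varphi_t(\rho)$.
\end{enumerate}
The defining formula also gives:
\begin{enumerate}
\item[(M3)] $\eps^\varphi_t(\rho)=1$ if $\varphi\circ L_\rho=d(\rho)^{-1}\varphi$, for instance if $\rho$ is an automorphism preserving $\varphi$.
\item[(M4)] $\eps_t^{\varphi\otimes\psi}(\rho\otimes\id)=\eps^\varphi_t(\rho)\otimes1$.
\end{enumerate}

\begin{defn}\label{def:inv}
Let $\alpha$ be a representation on $M$, and let $\Lambda$ be the group of those $t\in\bbR$ such that $\sigma_t^\varphi$ is isomorphic to some $\alpha_c$. Since $\alpha$ is fully faithful, there is a tensor functor $\nu:\Vect_\Lambda\to Z(\cC)$, unique up to isomorphism, such that $\alpha\circ\nu\cong\Sigma^\varphi|_\Lambda$ as tensor functors to $\cG(\alpha)$. It is braided by (M3). We call $(\Lambda,\nu)$ the \emph{modular invariant} of $\alpha$.
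\end{defn}

By (M2), this is independent of $\varphi$, and only depends on the isomorphism class of $\alpha$. Here, two modular data are isomorphic if their groups are equal and their functors are unitarily monoidally isomorphic. The kernel $\Lambda_0$ is the group $T(M)$ of those $t$ for which $\sigma_t^\varphi$ is inner. We write $n_t\in\Irr(\cC)$ for the object underlying $\nu(t)$, and call these objects \emph{modular}.

We will use the following two results. In both, $M$ is hyperfinite of type $\III_\lambda$, $0<\lambda\le1$.

\begin{thm}[Masuda--Tomatsu]\label{thm:MT}
Let $\rho,\rho'\in\End(M)$ be irreducible.
\begin{enumerate}
\item[\rm(a)] $\rho$ acts trivially on the central sequence algebra $M_\omega$ if and only if it is isomorphic to a modular automorphism {\rm\cite[Thm.~4.12, Lem.~4.10]{MT}}.
\item[\rm(b)] Suppose that $d(\rho)=d(\rho')$, and that the extensions of $\rho$ and $\rho'$ act on the center of the core by the same element of the flow of weights. Then $\rho$ and $\rho'$ are approximately unitarily equivalent {\rm\cite[Thm.~3.15]{MT}, \cite[Prop.~2.7]{Tom}}.
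\end{enumerate}
\end{thm}

A representation is \emph{centrally free} if no $\alpha_c$ with $c\in\Irr(\cC)\setminus\{1\}$ acts trivially on $M_\omega$.

\begin{thm}[{\cite[Thm.~D]{Tom}, see also \cite[\S3.2]{HP}}]\label{thm:Tom}
Let $\alpha$ and $\beta$ be centrally free representations of an amenable $\cC$ on $M$. If $\alpha_c$ and $\beta_c$ are approximately unitarily equivalent for every $c\in\Irr(\cC)$, then $\alpha\cong\beta$.
\end{thm}

\section{Existence and stable uniqueness}

From now on, $\cC$ is amenable and $0<\lambda\le1$.

\subsection{Existence}

\begin{prop}\label{prop:exist}
Let $(\Lambda,\nu)$ be a modular datum whose kernel is the group $T$ of the hyperfinite $\III_\lambda$ factor. Then it is the modular invariant of a representation on that factor.
\end{prop}

\begin{proof}
By \cite{HY}, $\cC$ has a representation on the hyperfinite $\II_1$ factor in which the left and right dimensions of the image of $c$ are both $d(c)$. After amplifying, we may identify $\cC$ with a full replete subcategory of $\End(N)$, where $N$ is the hyperfinite $\II_\infty$ factor and $\Tr\circ L_c=d(c)^{-1}\Tr$. Let $\alpha$ be the inclusion functor. Cocycle actions on a properly infinite factor can be perturbed to actions \cite{Sut}. We may therefore assume that $\nu$ is a commuting action $t\mapsto(g_t,e_t)$. As $\nu$ is braided, $e_s(g_t)=1$.

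Let $Q$ be the hyperfinite $\III_1$ factor, with a faithful normal state $\psi$. The action $(g_t\otimes\sigma^\psi_{-t},\,e_t\otimes1)$ commutes with $\alpha\otimes\id_Q$. Let $\hat\alpha$ be the resulting functor on the hyperfinite algebra $M=(N\bar\otimes Q)\rtimes\Lambda$. Let $\varphi$ be the dual weight of the invariant weight $\Tr\otimes\psi$. Then $\sigma_s^\varphi$ fixes the $\ell_t$, and restricts to $\id\otimes\sigma_s^\psi$.

Let $x=\sum x_t\ell_t$ be an intertwiner from $\sigma^\varphi_s\hat\alpha_c$ to $\hat\alpha_{c'}$. Then $x_t(1\otimes\sigma^\psi_{s-t}(q))=(1\otimes q)x_t$ for all $q\in Q$, so $x_t=0$ unless $t=s$. For $s=0$, this shows that $M$ is a factor and that $\hat\alpha$ is fully faithful. For $s\notin\Lambda$, it shows that $\sigma_s^\varphi$ does not occur in $\hat\alpha$.

For $t\in\Lambda$, the endomorphism $\hat\alpha_{g_t}$ fixes every $\ell_s$, so $\ell_t\in(\sigma_t^\varphi,\hat\alpha_{g_t})$. The left inverse of $\hat\alpha_c$ commutes with the expectation onto $N\bar\otimes Q$, so $\eps^\varphi_t(\hat\alpha_c)=1$ by (M3). The equation $\hat\alpha_c(\ell_t)=e_t(c)\ell_t$ thus says that $\ell_t$ is a morphism $\Sigma^\varphi_t\to\hat\alpha(\nu(t))$. These morphisms are monoidal. Hence the invariant of $\hat\alpha$ is $(\Lambda,\nu)$, and $T(M)=\Lambda_0$.

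Finally, let $\tilde Q$ be the core of $Q$, a factor. The core of $M$ is $(N\bar\otimes\tilde Q)\rtimes\Lambda$, and $t\in\Lambda$ acts by an inner automorphism exactly when $t\in\Lambda_0$. So the relative commutant of $N\bar\otimes\tilde Q$ is generated by eigenvectors of the dual flow with frequencies in $\Lambda_0$. The flow of weights is therefore periodic or trivial. Since $T(M)=\Lambda_0$, the factor $M$ is of type $\III_\lambda$.
\end{proof}

\subsection{Stable uniqueness}

Fix a modular datum $(\Lambda,\nu)$ as in Proposition~\ref{prop:exist}. Let now $Q$ be the hyperfinite $\III_\lambda$ factor, and let $\psi$ be a faithful normal state with $\sigma^\psi_t=\id$ for $t\in\Lambda_0$. Put
\[
P:=Q\rtimes_{\sigma^\psi}(\Lambda/\Lambda_0).
\]

\begin{lem}\label{lem:P}
$P$ is a type $\III$ factor which is an infinite tensor product of matrix algebras. Moreover, $\Lambda\subset T(P)$ and $P\bar\otimes P\cong P$.
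\end{lem}

\begin{proof}
The action is outer, so $P$ is a hyperfinite factor. Clearly $\Lambda\subset T(P)$. Comparing Fourier coefficients, one sees that the center of the core of $P$ is generated by the unitaries $\ell_t^*\psi^{it}$, $t\in\Lambda$. So the flow of weights is the translation flow on the compact group $\hat\Lambda$. The flow of weights of $P\bar\otimes P$ is the quotient of $\hat\Lambda\times\hat\Lambda$ by the closure of the antidiagonal copy of $\bbR$, which is again $\hat\Lambda$. Hyperfinite type III factors are classified by their flows \cite{Con76,Kri,Haa}, so $P\bar\otimes P\cong P$. Flows with pure point spectrum are approximately transitive, so $P$ is an infinite tensor product of matrix algebras by \cite{CW}.
\end{proof}

\begin{prop}\label{prop:stable}
Let $\alpha$ and $\beta$ be representations on the hyperfinite $\III_\lambda$ factor $M$, both with invariant $(\Lambda,\nu)$. Then $\alpha\otimes\id_P\cong\beta\otimes\id_P$.
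\end{prop}

\begin{proof}
Choose a faithful normal state $\varphi$ on $M$ with $\sigma_t^\varphi=\id$ for $t\in\Lambda_0$. Put $\chi=\varphi\otimes\psi$, a state on the hyperfinite $\III_\lambda$ factor $M\bar\otimes Q$.

If $\alpha_c\otimes\id_Q\cong\sigma_t^\varphi\otimes\sigma_t^\psi$, then $\sigma^\psi_t$ is inner, so $t\in\Lambda_0$ and $c=1$. Thus $\alpha\otimes\id_Q$ is centrally free by Theorem~\ref{thm:MT}(a), and so is $\beta\otimes\id_Q$. The center of the core is generated by $\chi^{it}$, $t\in\Lambda_0$. For simple $c$, the extension of $\alpha_c\otimes\id_Q$ multiplies $\chi^{it}$ by the scalar $\eps^\varphi_t(\alpha_c)$. So it acts as an element of the flow of weights. This scalar is the half-braiding of $\nu(t)$ with $c$, and is therefore the same for $\beta$. By Theorems~\ref{thm:MT}(b) and~\ref{thm:Tom}, there is an isomorphism $\alpha\otimes\id_Q\cong\beta\otimes\id_Q$.

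By (M4), we have the following three actions of $\Lambda$ commuting with $\alpha\otimes\id_Q$:
\[
S_t=(\sigma_t^\varphi\otimes\id,\ \eps_t^\varphi\otimes1),\qquad
\Sigma_t=\Sigma^\chi_t,\qquad
\Gamma_t=(\id\otimes\sigma^\psi_t,\ 1).
\]
They satisfy $S_s\Sigma_t=\Sigma_tS_s$ and $\Gamma_t=S_{-t}\Sigma_t$. Transport the corresponding three actions for $\beta$ along the above isomorphism, and call the results $S'$, $\Sigma'$, $\Gamma'$. They satisfy the same relations. By (M1), $\Sigma'=\Sigma^{\chi'}$ for the transported state $\chi'$, and this state is invariant under $S'$.

Both $S$ and $S'$ are isomorphic to $(\alpha\otimes\id_Q)\circ\nu$, so there is a monoidal isomorphism $u:S\to S'$. Let $v:\Sigma\to\Sigma'$ be the Connes cocycle. We claim that
\begin{equation}\label{eq:swap}
v_t\otimes u_s=u_s\otimes v_t .
\end{equation}
By (M3), $\eps_t^\chi(S_s)=\eps_t^{\chi'}(S_s')=1$. So (M2) gives $\eps_t^\chi(S'_s)=S'_s(v_t)^*v_t$, and the naturality of $\eps^\chi_t$ gives $u_s=\eps^\chi_t(S'_s)\sigma^\chi_t(u_s)$. Hence $v_t\sigma_t^\chi(u_s)=S'_s(v_t)u_s=u_sS_s(v_t)$, which is \eqref{eq:swap}.

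By \eqref{eq:swap}, $z_t:=u_{-t}\otimes v_t$ is a monoidal isomorphism $\Gamma\to\Gamma'$. On $\Lambda_0$, both actions are trivial, so $z$ restricts to a character. Extend this character to $\Lambda$ and divide $z$ by it. Then $z$ descends to $\Lambda/\Lambda_0$. The crossed products by $\Gamma$ and $\Gamma'$ are therefore isomorphic, and they are $\alpha\otimes\id_P$ and $\beta\otimes\id_P$.
\end{proof}

\section{Absorption}

In this section, $\alpha$ is a representation on the hyperfinite $\III_\lambda$ factor $M$, with invariant $(\Lambda,\nu)$. We write $L_c$ for the standard left inverse of $\alpha_c$.

\subsection{Central sequences}

Fix a free ultrafilter $\omega$. Let $M^\omega$ be the Ocneanu ultrapower, and let $\bbE:M^\omega\to M$ be the faithful expectation given by weak limits \cite{Ocn,AH}. The maps $\alpha_c$ and $L_c$ extend entrywise to $M^\omega$ \cite{MT}, and commute with $\bbE$. For $r>0$, let $A_r\subset M^\omega$ consist of the classes of the bounded sequences $(x_n)$ with
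\[
\lim_{n\to\omega}\|\varphi(x_n\,\cdot\,)-r\,\varphi(\,\cdot\,x_n)\|=0\qquad\text{for all }\varphi\in M_*.
\]
These are norm closed subspaces which commute with $M$, and $A_rA_s\subset A_{rs}$, $A_r^*=A_{1/r}$. The algebra $A_1=M_\omega$ is a finite von Neumann algebra with trace $\tau=\bbE$. For $x\in A_r$, we have $\sigma^\varphi_t(x)=r^{it}x$, because modular groups commute with ultrapowers \cite{AH}.

Let $x\in A_r$, $x'\in A_s$, and let $b,c\in\Irr(\cC)$. The bimodule property in \eqref{eq:left} shows that $L_c(x)\in A_r$. Since $x$ commutes with $M$, we have
\begin{equation}\label{eq:fusion}
L_bL_c(x)=\sum_ep_b(c,e)L_e(x),\qquad L_{n_t\otimes c}(x)=r^{-it}L_c(x).
\end{equation}
The element $\alpha_b(x)x'$ commutes with $\alpha_b(M)$, so its expectation is a scalar. Applying $L_b$, we get
\begin{equation}\label{eq:adj}
\bbE(\alpha_b(x)x')=\bbE(xL_b(x')).
\end{equation}
For a projection $y\in A_1$ and any $m\in M^\omega$, we have $\bbE(ym)=\bbE(my)=\bbE(ymy)$, hence
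\begin{equation}\label{eq:L1}
\|\bbE(ym)\|=\|\bbE(my)\|\le\tau(y)\|m\|.
\end{equation}

The next lemma is a form of Ocneanu's fast reindexation \cite{Ocn}.

\begin{lem}\label{lem:copy}
Let $B\subset M^\omega$ be a finite dimensional unital $*$-subalgebra spanned by elements of $\bigcup_rA_r$. Let $Y\subset M^\omega$ and $S\subset\Irr(\cC)$ be finite. Then there is a unital $*$-homomorphism $\pi:B\to Y'\cap M^\omega$ with $\pi(B\cap A_r)\subset A_r$ and
\[
\bbE\big(\alpha_b(\pi x)\,\pi(x')\,y\big)=\bbE(\alpha_b(x)x')\,\bbE(y)\qquad(x,x'\in B,\ b\in S,\ y\in Y).
\]
\end{lem}

\begin{proof}
Choose representing sequences for a basis of $B$ and for the elements of $Y$. Fix $n$, and let $k\to\omega$. Then $[x_k,y_n]\to0$ $*$-strongly, and $\alpha_b(x_k)x'_ky_n\to\bbE(\alpha_b(x)x')y_n$ weakly. The defining relations of $B$ and of the $A_r$ hold in the limit. Choose $k(n)$ so that all these conditions hold within $1/n$, when tested on the first $n$ terms of a dense sequence in $M_*$. Put $\pi(x)=(x_{k(n)})_n$.
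\end{proof}

We call $\pi(B)$ an \emph{independent copy} of $B$.

\begin{lem}\label{lem:y}
Let $I\subset\Irr(\cC)$ be a finite set of non-modular objects, and let $\gamma>0$. Then there is a non-zero projection $y\in A_1$ with $\|y\,\alpha_f(y)\|\le\gamma$ for all $f\in I$.
\end{lem}

\begin{proof}
For a finite partition of unity $\cP$ by projections of $A_1$, put
\[
\kappa_f(\cP):=\sum_{p\in\cP}\bbE(\alpha_f(p)p)=\sum_{p\in\cP}\tau(pL_f(p))\in[0,1].
\]
By Theorem~\ref{thm:MT}(a), there is a projection $p\in A_1$ with $\alpha_f(p)\ne p$. Then
\[
\kappa_f(\{p,1-p\})=1-\bbE\big((\alpha_f(p)-p)^2\big)<1.
\]
If $p'$ commutes with $p$ and $\alpha_f(p)p$, then $\alpha_f(pp')pp'=\alpha_f(p')p'\,\alpha_f(p)p$. So by Lemma~\ref{lem:copy}, every $\kappa_f$ is multiplicative under joining a partition with an independent copy of another one. Given $\eta>0$, we thus obtain $\cP$ with $\sum_{f\in I}\kappa_f(\cP)\le\eta$.

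Some non-zero $p\in\cP$ then satisfies $\tau(a)\le\eta\,\tau(p)$, where $a=\sum_fpL_f(p)p$. The spectral projection $y\le p$ of $a$ for the interval $[0,\eta]$ is non-zero, and $yL_f(y)y\le\eta$. By \eqref{eq:left},
\[
\alpha_f(y)\,y\,\alpha_f(y)\le d(f)^2\alpha_f\big(yL_f(y)y\big)\le d(f)^2\eta .
\]
It remains to take $\eta$ small.
\end{proof}

\subsection{F{\o}lner sets modulo $\Lambda$}

The group $\Lambda/\Lambda_0$ acts on $\Irr(\cC)$ by $c\mapsto n_t\otimes c$, preserving $d$ and the $p_b$. The stabilizer $G_c$ of $c$ is finite, as it consists of the modular summands of $c\otimes\bar c$. Put
\[
w(c):=d(c)^2/|G_c|,\qquad w(F):=\textstyle\sum_{c\in F}w(c).
\]

\begin{lem}\label{lem:F}
For every finite $S\subset\Irr(\cC)$ and $\epsilon>0$, there is a non-empty finite $F\subset\Irr(\cC)$, meeting each orbit at most once, such that
\[
\sum_{c\in F}\sum_{e\in\Lambda F}w(c)p_b(c,e)\ge(1-\epsilon)\,w(F)\qquad(b\in S).
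\]
\end{lem}

\begin{proof}
Let $F_0$ be as in \eqref{eq:Folner}. The function $f(c)=\#\{g\in\Lambda/\Lambda_0:gc\in F_0\}$ is constant on orbits. If $c$ runs over a set $X$ of orbit representatives, then $\sum_cw(c)f(c)=\sum_{c\in F_0}d(c)^2$. Moreover, $(f(c)-f(e))_+$ is at most the number of $g$ with $gc\in F_0$ and $ge\notin F_0$. Hence
\[
\sum_{b\in S}\sum_{c\in X}\sum_ew(c)p_b(c,e)\,(f(c)-f(e))_+\le\epsilon\sum_{c\in X}w(c)f(c).
\]
Write $f=\sum_{k\ge1}1_{\{f\ge k\}}$. Both sides are the sums of the corresponding expressions for these indicator functions. So the inequality holds for one of the non-zero ones, and we take $F=X\cap\{f\ge k\}$.
\end{proof}

\subsection{Almost invariant matrix algebras}

Let $h=\mathrm{diag}(p_1,\dots,p_m)$ be an invertible density matrix, and put
\[
\hat h(t):=|\Tr h^{1+it}|^2=\sum_{i,j}p_ip_j(p_i/p_j)^{it}.
\]
Note that $\hat h(t)=1$ if and only if $(p_i/p_j)^{it}=1$ for all $i,j$.

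An \emph{$h$-system} is a system of matrix units $E_{ij}\in A_{p_i/p_j}$. Its \emph{support} is $s=\sum E_{ii}$, and it is \emph{unital} if $s=1$. We necessarily have $\bbE(E_{ij})=\delta_{ij}p_i\tau(s)$. If $\hat h=1$ on $\Lambda_0$, then unital $h$-systems exist, because $M\cong M\bar\otimes\bigotimes_{\mathbb N}(M_m(\mathbb C),h)$. For $b\in\Irr(\cC)$, put
\begin{equation}\label{eq:z}
z_b(E):=\sum_{i,j}p_j\,\alpha_b(E_{ij})E_{ji},\qquad\zeta_b(E):=\bbE(z_b(E))\in\mathbb C.
\end{equation}
The element $z_b(E)$ is a convex combination, indexed by $j$, of contractions. It satisfies $z_b(E)E_{kl}=\alpha_b(E_{kl})z_b(E)$.

\begin{prop}\label{prop:local}
Let $S\subset\Irr(\cC)$ be finite with $1\in S$, and let $0<\epsilon<1/10$. Then there are a cyclic (possibly zero) group $\Lambda_0\subset H\subset\Lambda$ and a finite set $\Lambda_1\subset\Lambda$ with the following property. If $\hat h=1$ on $H$ and $\hat h\ge1-\epsilon$ on $\Lambda_1$, then there is a unital $h$-system $E$ with
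\[
\re\zeta_b(E)>1-10\epsilon\qquad(b\in S).
\]
The sets $H$ and $\Lambda_1$ only depend on $\cC$, $S$, $\epsilon$ and the map $t\mapsto n_t$.
\end{prop}

\begin{proof}
Let $F$ be as in Lemma~\ref{lem:F}. Let $H$ be generated by the $t\in\Lambda$ which stabilize some element of $F$. It contains $\Lambda_0$ with finite index, so it is cyclic. Let $F^+$ be the finite set of simple summands of the objects $c\otimes b$, $c\in F$, $b\in S$. Write each $e\in F^+\cap\Lambda F$ as $n_{t(e)}\otimes c'$ with $c'\in F$, and let $\Lambda_1$ be the set of these $t(e)$. Let $h$ be as in the statement.

Let $I$ be the set of non-modular simple summands of the objects $c\otimes\bar e$, $c\in F$, $e\in F^+$. Take $y$ from Lemma~\ref{lem:y}, for a small $\gamma$. By Lemma~\ref{lem:copy}, there is a unital $h$-system $(e_{ij})$ commuting with $y$. Put $x_{ij}=ye_{ij}$. Implied constants below may depend on $F$, $S$ and $h$, but not on $y$ or $\gamma$.

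\smallskip\noindent\emph{Step 1: a product formula.}
Let $c\in F$, and let $e\in F^+$ lie either in $F$ or outside $\Lambda F$. For $x,x'$ among the $x_{ij}$, we claim that
\begin{equation}\label{eq:prod}
w(c)L_c(x)L_e(x')=\delta_{c,e}L_c(xx')+\Xi,\qquad\|\Xi\|=O(\gamma),\quad\|\bbE\,\Xi\|=O(\gamma\tau(y)).
\end{equation}
Write $L_e=R^*\alpha_{\bar e}(\cdot)R$, and decompose $\alpha_c\alpha_{\bar e}=\sum_kV_k\alpha_{f_k}(\cdot)V_k^*$ into irreducibles. As $x$ commutes with $M$,
\[
L_c(x)L_e(x')=L_c\big(x\,\alpha_cL_e(x')\big)=\sum_kL_c\big(\alpha_c(R^*)V_k\;x\,\alpha_{f_k}(x')\;V_k^*\alpha_c(R)\big).
\]
If $f_k$ is not modular, then $x\,\alpha_{f_k}(x')=x\,y\alpha_{f_k}(y)\,\alpha_{f_k}(x')$ has norm at most $\gamma$. It also has left support under $y$. By \eqref{eq:L1}, these terms can be put into $\Xi$.

A modular $f_k$ only occurs when $c=e$, and then there are exactly $|G_c|$ of them. Each one fixes $x'$, because $\hat h=1$ on $H$. Moreover, $\alpha_c(R^*)V_kV_k^*\alpha_c(R)$ is the normalized partial trace of a projection onto an invertible summand of $c\otimes\bar c$. So it is the scalar $d(c)^{-2}$. This proves \eqref{eq:prod}.

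\smallskip\noindent\emph{Step 2: a system with small support.}
Put
\[
\tilde E_{ij}:=\sum_{c\in F}w(c)L_c(x_{ij})\in A_{p_i/p_j}.
\]
By \eqref{eq:prod}, these satisfy the relations of matrix units up to $O(\gamma)$ in norm. Also, $\sum_i\tau(\tilde E_{ii})=w(F)\tau(y)$. By \eqref{eq:fusion} and \eqref{eq:prod}, for $e\in F^+$ we have
\[
\bbE\big(\tilde E_{ij}L_e(x_{ji})\big)=O(\gamma\tau(y))+
\begin{cases}(p_i/p_j)^{it(e)}p_i\,\tau(y)&\text{if }e\in\Lambda F,\\0&\text{otherwise.}\end{cases}
\]
Define $\zeta_b(\tilde E)$ by \eqref{eq:z}. Using \eqref{eq:adj} and \eqref{eq:fusion}, we get for $b\in S$
\[
\zeta_b(\tilde E)=\tau(y)\sum_{c\in F}\sum_{e\in\Lambda F}w(c)p_b(c,e)\,\hat h(t(e))+O(\gamma\tau(y)).
\]
The main term is at least $(1-\epsilon)^2w(F)\tau(y)$.

We now correct $\tilde E$ to an $h$-system. Let $q\in A_1$ be the spectral projection of $\tilde E_{11}$ for $[\frac12,\infty)$, and let $V$ be the row $(\tilde E_{i1}q)_i$. Then $V^*V$ is within $O(\gamma)$ of $q\otimes1_m$. Let $(v_i)=V(V^*V)^{-1/2}$, the inverse being taken under $q\otimes 1_m$. Expanding it in a power series shows that $v_i\in A_{p_i/p_1}$. So $E_{ij}:=v_iv_j^*$ is an $h$-system, and $\|E_{ij}-\tilde E_{ij}\|=O(\gamma)$. Let $s$ be its support.

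Since $\tilde E_{ii}\ge0$ and $E_{ii}\tilde E_{ii}E_{ii}\ge(1-O(\gamma))E_{ii}$, we have $\tau(s)\le(1+O(\gamma))w(F)\tau(y)$. Next, put $D_{ij}=E_{ij}-\tilde E_{ij}$. The difference $\zeta_b(E)-\zeta_b(\tilde E)$ is a linear combination of the numbers
\[
\bbE\big(\alpha_b(D_{ij})E_{ji}\big)\qquad\text{and}\qquad
\bbE\big(\alpha_b(\tilde E_{ij})D_{ji}\big)=\sum_{c\in F}w(c)\,\bbE L_c\big(x_{ij}\,\alpha_cL_b(D_{ji})\big).
\]
By \eqref{eq:L1}, all of these are $O(\gamma\tau(y))$. So for $\gamma$ small enough, $E$ is non-zero and
\begin{equation}\label{eq:small}
\re\zeta_b(E)\ge(1-3\epsilon)\,\tau(s)\qquad(b\in S).
\end{equation}

\smallskip\noindent\emph{Step 3: a unital system.}
We have $\zeta_b(E)=\bbE(s\alpha_b(s)\,z_b(E)s)$. By the Cauchy--Schwarz inequality, $|\zeta_b(E)|^2\le\bbE(\alpha_b(s)s)\,\tau(s)$. By \eqref{eq:small}, the number
\[
\theta_b:=\bbE\big(\alpha_b(1-s)(1-s)\big)=1-2\tau(s)+\bbE(\alpha_b(s)s)\ \ge0
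\]
therefore satisfies $\tau(s)\le1-\theta_b\le(1+6\epsilon)\tau(s)$.

Let $U$ be any unital $h$-system. Let $U'$ be a copy of $U$ which is independent of the $E_{ij}$, the $\alpha_b(E_{ij})$, and the products of two such elements. Then $U^+:=E+(1-s)U'$ is a unital $h$-system. By Lemma~\ref{lem:copy},
\[
\zeta_b(U^+)=\zeta_b(E)+\theta_b\,\zeta_b(U)+\sum_ip_i^2\Big(\bbE\big(\alpha_b(E_{ii})(1-s)\big)+\bbE\big(\alpha_b(1-s)E_{ii}\big)\Big).
\]
The last sum is non-negative by \eqref{eq:adj}. Iterating $U\mapsto U^+$, we obtain unital $h$-systems $U_n$ with
\[
\liminf_n\re\zeta_b(U_n)\ge\frac{\re\zeta_b(E)}{1-\theta_b}\ge\frac{1-3\epsilon}{1+6\epsilon}\ge1-9\epsilon\qquad(b\in S).\qedhere
\]
\end{proof}

\subsection{The absorption theorem}

\begin{thm}\label{thm:absorb}
Let $P$ be as in Lemma~\ref{lem:P}. Then $\alpha\cong\alpha\otimes\id_P$.
\end{thm}

\begin{proof}
Let $1\in S_1\subset S_2\subset\cdots$ be finite sets exhausting $\Irr(\cC)$, and let $\epsilon_k=100^{-k}$. Let $H_k$ and $\Lambda_{1,k}$ be given by Proposition~\ref{prop:local} for $(S_k,\epsilon_k)$.

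\smallskip\noindent\emph{Step 1: a product decomposition of $P$.}
Write $P$ as an infinite tensor product of matrix algebras with invertible density matrices $a_n$. For $t\in T(P)$, we have $\sum_n(1-|\Tr a_n^{1+it}|)<\infty$ \cite{Con73}. So if $h$ is the tensor product of finitely many $a_n$ with $n\ge N$, then $\hat h(t)\to1$ uniformly as $N\to\infty$, for every $t\in\Lambda$.

Suppose that $H_k=t_0\bbZ$ is non-zero. Choose $\xi\in\bbR$ such that $e^{-it_0\xi}\Tr h^{1+it_0}\ge0$. Round each $\log p_i$ to the nearest point of $\xi+\frac{2\pi}{t_0}\bbZ$, and normalize. This gives a density matrix $h'$ with $\hat h'=1$ on $H_k$. The rounding errors $u_i$ are bounded by $\pi/|t_0|$, and $\sum p_i|u_i|\to0$ as $N\to\infty$. Hence $\|h-h'\|_1\to0$, and $\hat h'(t)\to1$ for every $t\in\Lambda$.

Summable perturbations of the states do not change an infinite tensor product. Neither does discarding finitely many factors, as $P$ is of type III. After grouping the factors into blocks, we may therefore assume that $P=\bigotimes_k(K_k,h_k)$, where $\hat h_k=1$ on $H_k$ and $\hat h_k\ge1-\epsilon_k$ on $\Lambda_{1,k}$.

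\smallskip\noindent\emph{Step 2: the recursion.}
Fix a faithful normal state $\varphi$ on $M$ and a dense sequence $\varphi_l\in M_*$. We construct commuting unital copies $K_k\subset M$, and unitaries $W^k_c\in M$ for $c\in\Irr(\cC)$, starting from $W^0_c=1$. We require that:
\begin{enumerate}
\item[(i)] $\alpha^k_c:=\Ad(W_c^{k*})\circ\alpha_c$ fixes $K_1,\dots,K_k$ pointwise.
\item[(ii)] For $c\in S_k$, the element $x=W^k_c-W_c^{k-1}$ satisfies $\varphi(x^*x),\varphi(xx^*)\le20\epsilon_k$.
\item[(iii)] $\|\varphi_l\circ\mathcal E_k-\varphi_l\|\le2^{-k}$ for $l\le k$, where $\mathcal E_k(x)=\sum_{i,j}p_je_{ij}xe_{ji}$ is the expectation onto $K_k'\cap M$ given by $h_k$.
\end{enumerate}
Suppose that this has been done up to $k-1$. Let $N$ be the relative commutant of $K_1,\dots,K_{k-1}$. By (i), intertwiners between products of the $\alpha^{k-1}_c$ lie in $N$. So these endomorphisms restrict to a representation on $N\cong M$, with the same modular objects $n_t$. Apply Proposition~\ref{prop:local} to it, and lift the resulting system to a sequence of unital matrix units $e_{ij}$ in $N$ \cite{Con75,Ocn}.

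Since $M$ is a matrix algebra over $N$, the relations defining $A_{p_i/p_j}$ hold for all functionals on $M$. They give $\|\varphi_l\circ\mathcal E_k-\varphi_l\|\to0$ along $\omega$. The contractions $z_c=\sum p_j\alpha^{k-1}_c(e_{ij})e_{ji}$ converge weakly to the scalars $\zeta_c$. We may thus pick a term of the sequence for which (iii) holds, and for which
\begin{equation}\label{eq:states}
\re\varphi(z_c)>1-10\epsilon_k,\qquad\re\varphi(W_c^{k-1}z_cW_c^{k-1*})>1-10\epsilon_k\qquad(c\in S_k).
\end{equation}
Let $K_k$ be spanned by these matrix units.

As $N$ is of type III, for every $c$ there is a unitary $u_c\in N$ with $u_cx=\alpha^{k-1}_c(x)u_c$ for $x\in K_k$. Then $u_c^*z_c$ is a contraction in the type III factor $K_k'\cap N$, whose unitaries are weakly dense in its unit ball. So for $c\in S_k$, we may choose $u_c$ such that \eqref{eq:states} holds with $u_c$ in place of $z_c$. We take $u_1=1$. Then $W^k_c:=W_c^{k-1}u_c$ satisfies (i) and (ii).

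\smallskip\noindent\emph{Step 3: the limit.}
By (ii), $W^k_c$ converges $*$-strongly to a unitary $W_c$. The endomorphisms $\Ad(W_c^*)\circ\alpha_c$ fix $K:=\bigvee_kK_k$ pointwise.

It remains to split off $K$, which is a standard argument \cite{Con75,Con85}. By (iii), the products $\mathcal E_m\mathcal E_{m+1}\cdots\mathcal E_n$ converge on the predual, as $n\to\infty$, to a normal expectation $\mathcal F_m$ onto the relative commutant of $\bigvee_{k\ge m}K_k$. Moreover, $\mathcal F_m(x)\to x$ weakly. The range of $\mathcal F_m$ is generated by $K_1,\dots,K_{m-1}$ and $K'\cap M$. So $M$ is generated by $K$ and $K'\cap M$, and both are factors. The restriction of $\mathcal F_1$ to $K$ is a normal state extending the product state, so $K\cong P$. Composing $\mathcal F_1$ with a normal state gives a normal product state on $M$, so $M=(K'\cap M)\bar\otimes K$ by \cite{Tak}.

Write $K\cong P\bar\otimes P$. We obtain $\alpha\cong\alpha'\otimes\id_P$ for a representation $\alpha'$ on $(K'\cap M)\bar\otimes P$. Hence $\alpha\otimes\id_P\cong\alpha'\otimes\id_{P\bar\otimes P}\cong\alpha$.
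\end{proof}

\section{Classification, subfactors and commutants}

\subsection{Representations and subfactors}

\begin{thm}[Thm.~\ref{A}]\label{thm:main}
Two representations of an amenable $\cC$ on the hyperfinite $\III_\lambda$ factor $M$, $0<\lambda\le1$, are isomorphic if and only if their modular invariants are isomorphic. Every modular datum with kernel $T(M)$ occurs.
\end{thm}

\begin{proof}
Existence is Proposition~\ref{prop:exist}. If $\alpha$ and $\beta$ have isomorphic invariants, then Theorem~\ref{thm:absorb} and Proposition~\ref{prop:stable} give
\[
\alpha\cong\alpha\otimes\id_P\cong\beta\otimes\id_P\cong\beta.\qedhere
\]
\end{proof}

Let $\iota:N\to M$ be a finite index inclusion of type III factors. We regard its standard invariant as the pair $(\cC,A)$, where $\cC\subset\End(N)$ is generated by $\bar\iota\iota$, and $A$ is the standard Q-system on $\bar\iota\iota$. It is amenable if $\cC$ is. The modular invariant of the inclusion is that of $\cC\subset\End(N)$.

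\begin{thm}[Thm.~\ref{B}]\label{thm:sub}
For $i=1,2$, let $N_i\subset M_i$ be a finite index inclusion of factors with amenable standard invariant, where $N_i$ is hyperfinite of type $\III_{\lambda_i}$, $\lambda_i>0$. The two inclusions are isomorphic if and only if some equivalence $(\cC_1,A_1)\simeq(\cC_2,A_2)$ matches their modular invariants.
\end{thm}

\begin{proof}
The condition is clearly necessary. If it holds, then the kernels agree, so $\lambda_1=\lambda_2$. By Theorem~\ref{thm:main}, the equivalence is induced by an isomorphism $N_1\to N_2$. This isomorphism carries $A_1$ to a Q-system which is unitarily equivalent to $A_2$. It therefore extends to an isomorphism $M_1\to M_2$ \cite{Lon}.
\end{proof}

\subsection{Commutants}

A Morita equivalence between $\cC_0$ and $\cC_1$ is an indecomposable $2\times2$ unitary multitensor category $\cC$ with these two corners. Choosing a simple object of the upper right corner, we get a Q-system $A\in\cC_0$. The other three corners are then the categories of right modules, left modules and bimodules over $A$ in $\cC_0$. Given a representation of $\cC_0$ on a type III factor $M_0$, let $M_0\subset M_1$ be the inclusion defined by $A$. Then $M_1$-modules are the same as unitary $A$-modules, and we obtain a fully faithful representation of $\cC$ on $M_0\oplus M_1$.

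For multifusion categories, the following lemma is \cite[Thm.~C]{HP}. We use Schauenburg's argument \cite{Sch}, which needs no finiteness assumption.

\begin{lem}\label{lem:corner}
The projections $\cC'\to\cC_0'$ and $\cC'\to\cC_1'$ are equivalences.
\end{lem}

\begin{proof}
By symmetry, it is enough to treat the first. Given $(X,e)\in\cC_0'$, put $X_0=X$ and $X_1=X\boxtimes A$. The unitary $e_A$ identifies $X_1$ with $A\boxtimes X$, so $X_1$ carries unitary right and left $A$-actions. They commute, by the naturality of $e$ with respect to the multiplication of $A$. Thus $X_1\in\Bim(M_1)$.

For $Y\in\cC_{ij}$, viewed as an object of $\cC_0$, we have $X_i\boxtimes_{M_i}Y=X\boxtimes Y$ and $Y\boxtimes_{M_j}X_j=Y\boxtimes X$. Naturality with respect to the action maps of $Y$ shows that $e_Y$ is an $M_i$-$M_j$-bimodule map between them. Naturality with respect to the coisometry $Y\boxtimes Y'\to Y\boxtimes_AY'$ gives the hexagon axiom. So $X_0\oplus X_1\in\cC'$, and we have constructed a section of the projection.

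Conversely, every object of $\cC'$ is of the form $X_0\oplus X_1$, since it commutes with the two summands of the unit. Its half-braiding with ${}_{M_0}L^2(M_1)_{M_1}$ is a unitary $X_0\boxtimes A\to X_1$. By the hexagon axiom, and by naturality with respect to the same maps as above, this unitary intertwines the $A$-actions and the half-braidings. So the section is an inverse.
\end{proof}

The same argument shows that the projections $Z(\cC)\to Z(\cC_i)$ are equivalences. This defines the equivalence $Z(\cC_0)\simeq Z(\cC_1)$.

\begin{thm}[Thm.~\ref{C}]\label{thm:comm}
Let $\cC_0$ and $\cC_1$ be Morita equivalent and amenable. Let $\alpha_i$ be a representation of $\cC_i$ on the hyperfinite $\III_{\lambda_i}$ factor, $\lambda_i>0$. If the modular invariants of $\alpha_0$ and $\alpha_1$ correspond under $Z(\cC_0)\simeq Z(\cC_1)$, then their commutants are equivalent $\rm W^*$-tensor categories.
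\end{thm}

\begin{proof}
Extend $\alpha_0$ to a representation of $\cC$ on $M_0\oplus M_1$ as above, and let $\beta$ be its restriction to $\cC_1$. The inclusion $\iota:M_0\to M_1$ has finite index. So $M_1$ is hyperfinite, and its flow of weights is again periodic or trivial.

The formula for $\eps_t$ makes sense for finite index homomorphisms between $M_0$ and $M_1$, and (M1) still holds. Indeed, tensoring with the hyperfinite $\III_1$ factor makes the two factors isomorphic, and then (M4) reduces this to the case of endomorphisms. So $\sigma_t^{M_0}\oplus\sigma_t^{M_1}$ carries a half-braiding with $\cC$, monoidal in $t$. As $\sigma_t^{M_1}$ is a summand of $\iota\sigma_t^{M_0}\bar\iota$, and symmetrically, one of the two automorphisms lies in $\cC$ if and only if the other does. The invariants of $\alpha_0$ and $\beta$ are thus the two projections of a single functor $\Vect_\Lambda\to Z(\cC)$.

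Hence $\beta$ and $\alpha_1$ have isomorphic invariants. In particular, $M_1$ is of type $\III_{\lambda_1}$, and $\beta\cong\alpha_1$ by Theorem~\ref{thm:main}. Isomorphic representations have equivalent commutants, so the result follows from Lemma~\ref{lem:corner}.
\end{proof}

{\footnotesize
\begin{thebibliography}{KST98}
\bibitem[AH14]{AH} H. Ando and U. Haagerup, \emph{Ultraproducts of von Neumann algebras}, J. Funct. Anal. \textbf{266} (2014).
\bibitem[Con73]{Con73} A. Connes, \emph{Une classification des facteurs de type III}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973).
\bibitem[Con75]{Con75} A. Connes, \emph{Outer conjugacy classes of automorphisms of factors}, Ann. Sci. \'Ecole Norm. Sup. \textbf{8} (1975).
\bibitem[Con76]{Con76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976).
\bibitem[Con85]{Con85} A. Connes, \emph{Factors of type $III_1$, property $L'_\lambda$ and closure of inner automorphisms}, J. Operator Theory \textbf{14} (1985).
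\bibitem[CW85]{CW} A. Connes and E. J. Woods, \emph{Approximately transitive flows and ITPFI factors}, Ergodic Theory Dynam. Systems \textbf{5} (1985).
\bibitem[Haa87]{Haa} U. Haagerup, \emph{Connes' bicentralizer problem and uniqueness of the injective factor of type $III_1$}, Acta Math. \textbf{158} (1987).
\bibitem[HI98]{HI} F. Hiai and M. Izumi, \emph{Amenability and strong amenability for fusion algebras with applications to subfactor theory}, Internat. J. Math. \textbf{9} (1998).
\bibitem[HP23]{HP} A. Henriques and D. Penneys, \emph{Representations of fusion categories and their commutants}, Selecta Math. \textbf{29} (2023), arXiv:2004.08271.
\bibitem[HY00]{HY} T. Hayashi and S. Yamagami, \emph{Amenable tensor categories and their realizations as AFD bimodules}, J. Funct. Anal. \textbf{172} (2000).
\bibitem[Izu93]{Izu93} M. Izumi, \emph{On type II and type III principal graphs of subfactors}, Math. Scand. \textbf{73} (1993).
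\bibitem[Izu03]{Izu03} M. Izumi, \emph{Canonical extension of endomorphisms of type III factors}, Amer. J. Math. \textbf{125} (2003).
\bibitem[Izu17]{Izu17} M. Izumi, \emph{A Cuntz algebra approach to the classification of near-group categories}, Proc. Centre Math. Appl. Austral. Nat. Univ. \textbf{46} (2017).
\bibitem[Kri76]{Kri} W. Krieger, \emph{On ergodic flows and the isomorphism of factors}, Math. Ann. \textbf{223} (1976).
\bibitem[KST92]{KST92} Y. Kawahigashi, C. Sutherland and M. Takesaki, \emph{The structure of the automorphism group of an injective factor and the cocycle conjugacy of discrete abelian group actions}, Acta Math. \textbf{169} (1992).
\bibitem[KST98]{KST98} Y. Katayama, C. Sutherland and M. Takesaki, \emph{The characteristic square of a factor and the cocycle conjugacy of discrete group actions on factors}, Invent. Math. \textbf{132} (1998).
\bibitem[Loi96]{Loi} P. H. Loi, \emph{On automorphisms of subfactors}, J. Funct. Anal. \textbf{141} (1996).
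\bibitem[Lon94]{Lon} R. Longo, \emph{A duality for Hopf algebras and for subfactors I}, Comm. Math. Phys. \textbf{159} (1994).
\bibitem[Mas05]{Mas} T. Masuda, \emph{An analogue of Connes--Haagerup approach for classification of subfactors of type $III_1$}, J. Math. Soc. Japan \textbf{57} (2005).
\bibitem[MT09]{MT} T. Masuda and R. Tomatsu, \emph{Approximate innerness and central triviality of endomorphisms}, Adv. Math. \textbf{220} (2009).
\bibitem[Ocn85]{Ocn} A. Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math. \textbf{1138}, Springer, 1985.
\bibitem[Pop94]{Pop94} S. Popa, \emph{Classification of amenable subfactors of type II}, Acta Math. \textbf{172} (1994).
\bibitem[Pop95]{Pop95} S. Popa, \emph{Classification of subfactors and their endomorphisms}, CBMS Regional Conference Series \textbf{86}, 1995.
\bibitem[Sch01]{Sch} P. Schauenburg, \emph{The monoidal center construction and bimodules}, J. Pure Appl. Algebra \textbf{158} (2001).
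\bibitem[ST89]{ST} C. Sutherland and M. Takesaki, \emph{Actions of discrete amenable groups on injective factors of type $III_\lambda$, $\lambda\ne1$}, Pacific J. Math. \textbf{137} (1989).
\bibitem[Sut80]{Sut} C. Sutherland, \emph{Cohomology and extensions of von Neumann algebras II}, Publ. Res. Inst. Math. Sci. \textbf{16} (1980).
\bibitem[Tak58]{Tak} M. Takesaki, \emph{On the direct product of $W^*$-factors}, T\^ohoku Math. J. \textbf{10} (1958).
\bibitem[Tom21]{Tom} R. Tomatsu, \emph{Centrally free actions of amenable $C^*$-tensor categories on von Neumann algebras}, Comm. Math. Phys. \textbf{383} (2021), arXiv:1812.04222.
\end{thebibliography}}

\end{document}
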